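\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GaG}{\Gamma\backslash G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

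\begin{document}
\title[Sharp equidistribution rates for horocycles]{Sharp equidistribution rates for the horocycle flow on geometrically finite hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the error terms in the equidistribution of non-closed horocycles on geometrically finite hyperbolic surfaces of infinite area. If there is a cusp, we find the exact order of the remainder, up to the square root of a logarithm when $\frac12$ is a resonance. If there is no cusp, we expand horocycle integrals in finitely many resonance terms, with a remainder that is essentially the square root of the main term.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Throughout, $G=\mathrm{PSL}(2,\RR)$, $K=\mathrm{PSO}(2)$, and $\Gamma<G$ is a discrete, finitely generated, torsion-free and non-elementary subgroup for which $\cM=\Gamma\backslash\mathbb H$ has infinite area. Put
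\[
n_t=\pm\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_y=\pm\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad B_T=[-T,T].
\]
We study the horocycle integrals $\int_{-T}^Tf(xn_t)\,dt$, $x\in\GaG$, for large $T$.

On surfaces of finite area, non-closed horocycles equidistribute by a theorem of Dani and Smillie \cite{DS}. The deviations from the limit were studied by Burger \cite{Bu}, Flaminio and Forni \cite{FF}, Str\"ombergsson \cite{St}, and Bufetov and Forni \cite{BF}.

In infinite area, the Haar measure is replaced by the Burger--Roblin measure $m^{\mathrm{BR}}$ \cite{Bu,Ro}. Call $x=\Gamma g$ \emph{radial} if $g\cdot\infty$ is a radial limit point of $\Gamma$. Let $\mu_x$ be the Patterson--Sullivan measure on the horocycle $t\mapsto xn_t$, regarded as a measure on $\RR$. Maucourant and Schapira \cite{MS} (see also Mohammadi and Oh \cite{MO}) proved that
\begin{equation}\label{qual}
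\lim_{T\to\infty}\frac1{\mu_x(B_T)}\int_{-T}^Tf(xn_t)\,dt=\fm(f):=\frac{m^{\mathrm{BR}}(f)}{m^{\mathrm{BMS}}(\GaG)}
\end{equation}
for all radial $x$ and all $f\in C_c(\GaG)$. Here $m^{\mathrm{BMS}}$ is the Bowen--Margulis--Sullivan measure, and all measures are normalized as in \cite{Ed}.

Edwards \cite{Ed} made \eqref{qual} effective. He gave an explicit rate, recalled in \eqref{edw} below, when the critical exponent exceeds $\frac12$. For convex cocompact $\Gamma$ he gave a rate $T^{-\eta_\Gamma}$ with an unspecified $\eta_\Gamma>0$. Tamam and Warren \cite{TW} later obtained a power saving, also with an unspecified exponent, for Diophantine points in higher dimensions. Our aim is to find the true size of the error on surfaces. The answer depends on whether $\cM$ has a cusp.

\subsection{Heights, eigenvalues and resonances}
Let $\Lambda$ be the limit set of $\Gamma$ and $\delta\in(0,1)$ its critical exponent. Given a cusp, conjugate $\Gamma$ so that the cusp is at $\infty$ and its stabilizer is generated by $n_1$. The \emph{invariant height} is $\cY(\Gamma n_ua_yk)=y$ for $y>1$, $k\in K$. The cusp regions $\{y>1\}$ are embedded and disjoint, and $\cY=1$ outside them. The function $\log\cY$ is $1$-Lipschitz on $\cM$. If $x$ is a radial point of a compact set $\Omega$, then (see \cite[Sections 1, 4 and 8]{Ed})
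\begin{equation}\label{shadow}
\lim_{T\to\infty}\frac{\cY(xa_T)}T=0,\qquad \mu_x(B_T)\gg_\Omega T^\delta\cY(xa_T)^{1-\delta}\quad\text{for }T\gg_\Omega1.
\end{equation}
We write $\cS^m$ for the $L^2$-Sobolev space of order $m$ on $\GaG$, and $\|f\|_{N^\alpha}=\sup|f|\cY^{-\alpha}$.

If $\delta>\frac12$, which is always so when there is a cusp, the eigenvalues of $-\Delta$ on $L^2(\cM)$ are $s_j(1-s_j)$, where $\delta=s_0>s_1\geq\dots\geq s_{j_0}>\frac12$. The \emph{resonances} are the poles of the meromorphic continuation of $(-\Delta-s(1-s))^{-1}$. Put
\[
\kappa=1\ \text{ if $\tfrac12$ is a resonance},\qquad \kappa=0\ \text{ otherwise}.
\]
If $\Gamma$ is convex cocompact, the resonances in $\Re s>0$ are the zeros there of the Selberg zeta function $Z(s)$. This function has a simple zero at $\delta$ and no other zero in $\Re s\geq\delta$; see \cite{Bo}. In this case we set
\[
\Theta=\sup\{\Re s: Z(s)=0,\ s\neq\delta\}.
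\]

\subsection{Main results}
Write $Y=\cY(xa_T)$. For $\delta>\frac12$, the error in \eqref{qual} is bounded in \cite[Theorem 1]{Ed} by a multiple of
\begin{equation}\label{edw}
(Y/T)^{\delta-s_1}+(Y/T)^{\delta-\frac12}\log^3(2+T/Y),
\end{equation}
where $s_1=\frac12$ if $j_0=0$. Under the same hypotheses we prove the following.

\begin{thm}\label{main1}
Let $\frac12<\delta<1$, let $\Omega\subset\GaG$ be compact, and let $0\leq\alpha<\frac12$. For every radial $x\in\Omega$, every $f\in\cS^4$ with $\|f\|_{N^\alpha}<\infty$, and every $T\geq1$,
\begin{align*}
\int_{-T}^Tf(xn_t)\,dt={}&\fm(f)\mu_x(B_T)+\sum_{j=1}^{j_0}\Psi_j(f;xa_T)\,T^{s_j}\\
&+O_{\Gamma,\Omega,\alpha}\Big(\big(\|f\|_{\cS^4}+\|f\|_{N^\alpha}\big)(TY)^{\frac12}\log^{\kappa/2}(2+T/Y)\Big).
\end{align*}
Here $\fm$ is extended to $\cS^3$ by continuity. The coefficients $\Psi_j$, defined in \eqref{Psidef}, are linear in $f$ and satisfy $|\Psi_j(f;z)|\ll_\Gamma\|f\|_{\cS^3}\cY(z)^{1-s_j}$.
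\end{thm}

By \eqref{shadow}, the factor $\log^3$ in \eqref{edw} can therefore be deleted if $\frac12$ is not a resonance, and replaced by $\log^{1/2}$ if it is. In the presence of a cusp, the order $(TY)^{1/2}$ is attained at every radial point.

\begin{thm}\label{main2}
Suppose that $\cM$ has a cusp. There is an $f\in C_c^\infty(\GaG)$ for which $\fm(f)$ and all $\Psi_j(f;\cdot)$ vanish, and
\[
\limsup_{T\to\infty}\ \big(T\cY(xa_T)\big)^{-\frac12}\Big|\int_{-T}^Tf(xn_t)\,dt\Big|>0\qquad\text{for every radial }x.
\]
\end{thm}

Without cusps, and for compactly supported $f$, the exponent $\frac12$ can be lowered to $\frac\delta2+\epsilon$. This holds for every $\delta\in(0,1)$.

\begin{thm}\label{main3}
Let $\Gamma$ be convex cocompact.
\begin{enumerate}[(i)]
\item Let $\frac\delta2<\sigma<\delta$ and let $\Omega\subset\GaG$ be compact. The set $\mathcal R_\sigma$ of zeros $s\neq\delta$ of $Z$ with $\Re s\geq\sigma$ is finite. For every $f\in\cS^3$ supported in $\Omega$, every radial $x\in\GaG$, and every $T\geq1$,
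\begin{align*}
\int_{-T}^Tf(xn_t)\,dt={}&\fm(f)\mu_x(B_T)+\sum_{s\in\mathcal R_\sigma}\sum_{k=0}^{k_s}b_{s,k}(f;xa_T)\,T^s\log^kT\\
&+O_{\Gamma,\Omega,\sigma}\big(\|f\|_{\cS^3}T^\sigma\big).
\end{align*}
Here $k_s$ depends only on $\Gamma$ and $s$. The maps $f\mapsto b_{s,k}(f;\cdot)$ are linear and of finite rank, and $\sup|b_{s,k}(f;\cdot)|\ll\|f\|_{\cS^3}$.
\item Let $\sigma>0$. Suppose that for each $f\in C_c^\infty(\GaG)$ we have $\int_{-T}^Tf(xn_t)\,dt=\fm(f)\mu_x(B_T)+O_f(T^\sigma)$, uniformly over radial $x$ and $T\geq1$. Then $\sigma\geq\Theta$.
\end{enumerate}
\end{thm}

\begin{remark}
By (i), every $\eta_\Gamma<\min\{\delta-\Theta,\frac\delta2\}$ is admissible in \cite[Theorem 2]{Ed}. Theorem \ref{main2} explains the restriction to convex cocompact groups: with a cusp, the remainder left by the eigenvalue terms need not be $o(T^{1/2})$.
\end{remark}

\begin{remark}
Jakobson and Naud \cite{JN} conjectured that $\frac\delta2$ is the infimum of those $\sigma$ for which $\mathcal R_\sigma$ is finite. Part (i) requires the finiteness half of this conjecture, together with a polynomial resolvent bound. The spectral gaps in \cite{Na,BD1,BD2,CD,So} do not reach $\frac\delta2$, so we prove what is needed in Sections \ref{schottky}--\ref{transfer}.
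\end{remark}

\begin{remark}
Two points are left open. First, we do not decide whether the factor $\log^{1/2}$ is necessary when $\kappa=1$. Second, Theorem \ref{main3} places the infimum of the admissible exponents in (ii) between $\Theta$ and $\max\{\Theta,\frac\delta2\}$, so it equals $\Theta$ whenever $\Theta\geq\frac\delta2$. The other half of the Jakobson--Naud conjecture predicts that $\Theta\geq\frac\delta2$ always holds. We do not prove this.
\end{remark}

\subsection{Overview of article}
Sections \ref{harmonic}--\ref{proof12} contain the proofs of Theorems \ref{main1} and \ref{main2}. Like \cite{St,Ed}, they rest on Burger's differential equation \cite{Bu}. The logarithms are removed by three facts: the spectral measure is small near $\frac14$, constant terms obey a one-dimensional wave equation, and the source term in Burger's equation nearly vanishes along a geodesic that is leaving a cusp.

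Sections \ref{schottky}--\ref{proof3}, which prove Theorem \ref{main3}, can be read independently. The main technical result is Proposition \ref{fup}, a fractal uncertainty principle in the sense of Dyatlov and Zahl \cite{DZa}. We show that if its best exponent were not the square-root exponent, then it could be improved at most dilations. The nonlinearity of $\Gamma$ prevents the remaining dilations from occurring at every scale, and this gives a contradiction.

Several ingredients come from earlier work. Submultiplicativity of uncertainty norms appears in Dyatlov and Jin \cite{DJ}, and fourth moments are used in \cite{DZa,CD}. The application of Bourgain's sum-product estimate to Schottky groups is due to Bourgain and Dyatlov \cite{BD1}. Section \ref{transfer} is modelled on Dyatlov and Zworski \cite{DZw}. Section \ref{proof3} uses renewal sums as in Lalley \cite{La}, and its coefficients are analogues of the finitely additive measures of \cite{BF}.

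All implied constants may depend on $\Gamma$.

\section{Constant Terms and Sobolev Inequalities}\label{harmonic}
Let $\pi$ be the right regular representation on $L^2(\GaG)$. Put
\[
H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad X_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad X_-=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
The Casimir operator $\cC=H^2-H+X_+X_-$ acts as $\Delta$ on $K$-invariant functions. Let $\cD=-\cC-\frac14$. The classification of the unitary dual of $G$ gives
\[
L^2(\GaG)=\bigoplus_{j=0}^{j_0}\cH_j\oplus\cH_{\mathrm p}\oplus\cH_{\mathrm d}.
\]
Here $\cH_j$ is a complementary series representation, on which $\cD=-(s_j-\frac12)^2$. The space $\cH_{\mathrm p}$ is a direct integral of principal series, on which $\cD\geq0$. The space $\cH_{\mathrm d}$ is a direct sum of discrete series, on which $\cD\leq-\frac14$. We write $f_j,f_{\mathrm p},f_{\mathrm d}$ for the components of $f$. Bounded functions of $\cD$ commute with $\pi$, so they are bounded on every $\cS^m$.

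In the coordinates of a cusp, the \emph{constant term} of $u$ is $u^0(g)=\int_0^1u(\Gamma n_vg)\,dv$. Fix a large ball $\mathcal B$ about the identity for a left-invariant metric on $G$, and let $\|u\|_z$ be the $\cS^2$-norm of the restriction of $u$ to $z\mathcal B$.

\begin{lem}\label{sob}
Let $u\in\cS^2$ and $z\in\GaG$.
\begin{enumerate}[(i)]
\item We have $|u(z)|\ll\cY(z)^{1/2}\|u\|_z$. If $z$ is in a cusp region, then $|u(z)-u^0(z)|\ll\|u\|_z$.
\item If $u\in\cH_j$, then $|u(z)|\ll\cY(z)^{1-s_j}\|u\|_{\cS^2}$. If $u\in\cH_{\mathrm d}$, then $|u(z)|\ll\|u\|_{\cS^2}$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $h\mapsto zh$ is at most $O(\cY(z))$-to-one on $\mathcal B$. By the Sobolev embedding theorem in dimension three, $h\mapsto u(zh)$ therefore has $C^{1/2}$-norm $O(\cY(z)^{1/2}\|u\|_z)$. The constant term averages this function over elements $h$ within $O(1/\cY(z))$ of the identity. This proves (i).

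On constant terms, $\cC$ acts as $y^2\partial_y^2$. Since $y^{s_j}$ is not square integrable in a cusp, $u\in\cH_j$ has $u^0(a_yk)=c(k)y^{1-s_j}$. Taking $y=1$ gives $|c(k)|\ll\|u\|_{\cS^2}$.

A discrete series subrepresentation is generated by a vector killed by the raising or the lowering operator. The constant term of this vector has modulus $cy^l$ with $l\geq1$, so it vanishes. The vanishing of $u^0$ on $G$ is a closed $G$-invariant condition, hence it holds throughout $\cH_{\mathrm d}$. Now (ii) follows from (i).
\end{proof}

\section{The Bottom of the Continuous Spectrum}
Let $d(z)$ be the distance in $\cM$ from the projection of $z$ to a fixed base point, and let $\chi=e^{-\epsilon d}$. We use the following facts about surfaces of infinite area; see Guillop\'e and Zworski \cite{GZ} and \cite[Chapters 6--8]{Bo}. The operator $-\Delta$ has no eigenvalue in $[\frac14,\infty)$. For each $\epsilon>0$, the family $\mathsf R(s)=\chi(-\Delta-s(1-s))^{-1}\chi$ of bounded operators on $L^2(\cM)$ continues meromorphically across the line $\Re s=\frac12$. Its only possible pole on this line is at $s=\frac12$, and that pole is at most simple.

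For $r\geq0$ put
\[
S(r)=\frac{\sin(r\sqrt{\cD})}{\sqrt{\cD}}\quad\text{on }\cH_{\mathrm p},\qquad w(r)=(1+r)^{\kappa/2}.
\]

\begin{lem}\label{threshold}
There is an $\epsilon\in(0,\frac14)$ such that $\|\chi S(r)f\|_{L^2}\ll w(r)\|f\|_{\cS^1}$ for all $f\in\cH_{\mathrm p}\cap\cS^1$ and $r\geq0$.
\end{lem}
\begin{proof}
For $0<\lambda\leq1$ let $P_\lambda=\one_{[0,\lambda^2]}(\cD)$. Let $A_n$ be the norm of $\chi P_\lambda$ on the vectors of weight $2n$. On $L^2(\cM)$, Stone's formula gives
\[
\chi P_\lambda\chi=\frac1{\pi i}\int_0^\lambda\big(\mathsf R(\tfrac12-iv)-\mathsf R(\tfrac12+iv)\big)\,v\,dv.
\]
The integrand is $O(v^{2-2\kappa})$, so $A_0\ll\lambda^{3/2-\kappa}$.

Let $n\geq0$ and $m=n+\frac12$. Let $E\in\mathfrak g_{\mathbb C}$ be the raising operator, normalized so that $E^*E=\cD+m^2$ in weight $2n$. Within the range of $P_\lambda$, it maps weight $2n$ onto weight $2n+2$. For $u$ of weight $2n$ in that range we have $\|Eu\|\geq m\|u\|$. Since $|E\chi|\ll\epsilon\chi$, integration by parts gives
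\begin{align*}
\|\chi Eu\|^2&\leq|\langle\chi u,\chi E^*Eu\rangle|+C\epsilon\|\chi u\|\,\|\chi Eu\|\\
&\leq(m^2+1)A_n^2\|u\|^2+C\epsilon A_n\|u\|\,\|\chi Eu\|
\end{align*}
with an absolute constant $C$. Hence $A_{n+1}\leq(\sqrt{1+m^{-2}}+C\epsilon/m)A_n$, and so $A_n\ll(1+n)^{C\epsilon}A_0$. Complex conjugation gives $A_{-n}=A_n$.

Take $\epsilon\leq1/C$. As $\chi$ is $K$-invariant, different weights remain orthogonal, and $\|\chi P_\lambda f\|\ll\lambda^{3/2-\kappa}\|f\|_{\cS^1}$. A dyadic decomposition of the spectrum now yields
\[
\|\chi S(r)f\|\ll\Big(1+\sum_{l\geq0}2^{-l(3/2-\kappa)}\min\{r,2^l\}\Big)\|f\|_{\cS^1}\ll w(r)\|f\|_{\cS^1}.\qedhere
\]
\end{proof}

\begin{prop}\label{wave}
Let $0\leq\alpha<\frac12$, and let $f\in\cH_{\mathrm p}$ satisfy $\|f\|_{\cS^4}+\|f\|_{N^\alpha}\ll1$. Let $X\in\{1,H,X_+,X_-\}$ and $u=S(r)Xf$. Then $\|u\|_z\ll e^{\epsilon d(z)}w(r)$ for all $z$. If $z$ is in a cusp region, then
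\[
|u^0(z)|\ll_\alpha\cY(z)^{1/2}\,w\big((r-\log\cY(z))_+\big).
\]
\end{prop}
\begin{proof}
The first bound is Lemma \ref{threshold}, applied to the derivatives of $f$ of order at most three.

For the second, fix $k\in K$ and put $v(r,\tau)=e^{-\tau/2}u^0(a_{e^\tau}k)$ for $r,\tau\geq0$. Since $\partial_r^2u=(\cC+\frac14)u$, the $C^1$ function $v$ is a weak solution of $\partial_r^2v=\partial_\tau^2v$. Its initial data are $v(0,\tau)=0$ and $\partial_rv(0,\tau)=v_1(\tau):=e^{-\tau/2}(Xf)^0(a_{e^\tau}k)$. By d'Alembert's formula,
\[
v(r,\tau)=v\big((r-\tau)_+,(\tau-r)_+\big)+\frac12\int_{|r-\tau|}^{r+\tau}v_1.
\]
The first term vanishes if $r\leq\tau$. Otherwise it is $O(w(r-\tau))$, by the first bound at height one.

We have $|f|\ll\cY^\alpha$, and $|X^2f|\ll\cY^{1/2}$ by Lemma \ref{sob}. Landau's inequality along the flow of $X$ then gives $|Xf|\ll\cY^{\alpha/2+1/4}$. Thus $v_1$ decays exponentially, and the integral is $O_\alpha(1)$.
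\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{proof12}
\subsection{Burger's equation}
Assume that $\|f\|_{\cS^4}+\|f\|_{N^\alpha}\leq1$. We may increase $\alpha$ so that $\alpha\geq1-s_{j_0}$. Lemma \ref{sob}(ii) then gives $\|f_{\mathrm p}\|_{N^\alpha}\ll1$, so the components of $f$ can be treated separately. Put
\[
R=\log T,\qquad L=\log^{\kappa/2}(2+T/Y),\qquad \Phi(r)=e^{-r/2}\int_{-T}^T\pi(n_ta_{e^r})f\,dt.
\]
The integral to be estimated is $\Phi(0)(x)$. We have $\pi(n_ta_y)X_+=y\,\partial_t\pi(n_ta_y)$ and $\pi(n_ta_y)H=y\,\partial_y\pi(n_ta_y)$. The formula for $\cC$ therefore gives the following identity in $\cS^2$:
\begin{equation}\label{ode}
\Phi''+\cD\Phi=-b,\qquad b(r)=e^{r/2}\big(\pi(n_Ta_{e^r})-\pi(n_{-T}a_{e^r})\big)X_-f.
\end{equation}
Note that $\Phi'$ is obtained from $\Phi$ on replacing $f$ by $(H-\frac12)f$.

For $|t|\leq T$ and $r\leq R$, the point $z=xn_ta_{e^r}=xa_Tn_{t/T}a_{e^{r-R}}$ lies within $R-r+O(1)$ of $xa_T$. Hence
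\begin{equation}\label{heights}
e^r\cY(z)\ll TY,\qquad r-\log\cY(z)\leq\log(T/Y)+O(1).
\end{equation}

\subsection{The principal series}
Let $f\in\cH_{\mathrm p}$. By \eqref{ode}, the derivative of $\cos(r\sqrt\cD)\Phi(r)-S(r)\Phi'(r)$ is $S(r)b(r)$. Thus
\begin{equation}\label{duhamel}
\Phi(0)=\cos(R\sqrt\cD)\Phi(R)-S(R)\Phi'(R)-\int_0^RS(r)b(r)\,dr.
\end{equation}
Since $x\in\Omega$ is radial, $xa_T$ stays within a bounded distance of the convex core. The core consists of a compact set and the cusp regions, so $d(xa_T)\leq\log Y+O(1)$. Also $Y^\epsilon w(R)\ll Y^{1/2}L$. For $z$ as in \eqref{heights} with $r\geq0$, and $u=S(r)Xf$, Proposition \ref{wave} now gives
\begin{equation}\label{ubounds}
\|u\|_z\ll e^{\epsilon(R-r)}Y^{1/2}L,\qquad |u^0(z)|\ll\cY(z)^{1/2}L.
\end{equation}
By \eqref{ubounds} and Lemma \ref{sob}(i), the first two terms of \eqref{duhamel}, evaluated at $x$, are $O((TY)^{1/2}L)$.

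For the third term, put $z_r=xn_{\pm T}a_{e^r}$. We replace $(S(r)X_-f)(z_r)$ by its constant term when $\cY(z_r)>2$, and by zero otherwise. The resulting error is
\[
\ll\int_0^Re^{r/2}e^{\epsilon(R-r)}Y^{1/2}L\,dr\ll(TY)^{1/2}L.
\]

In a cusp, write $z_r=\Gamma n_va_yk$, and let $\varphi_r$ be the angle between this tangent vector and the downward vertical. The element $\mathrm{Ad}(k^{-1})X_+$ annihilates constant terms at $z_r$, and it equals $-X_-+O(\varphi_r)$. So \eqref{ubounds} improves to
\[
|(S(r)X_-f)^0(z_r)|\ll\varphi_r\,\cY(z_r)^{1/2}L.
\]

Consider a maximal subinterval of $[0,R]$ on which $\cY(z_r)>1$, and let $r_1$ be its right endpoint. On it, $\cY(z_r)=Y_*/\cosh(r-r_*)$ and $\varphi_r\ll\min\{1,e^{r_*-r}\}$ for some $Y_*$ and $r_*$; vertical geodesics are limiting cases. Consequently
\[
(e^r\cY(z_r))^{1/2}\asymp(e^{r_*}Y_*)^{1/2}\min\{1,e^{r-r_*}\}.
\]
The integral of $\varphi_r(e^r\cY(z_r))^{1/2}$ over the subinterval is therefore $O((e^{r_1}\cY(z_{r_1}))^{1/2})$.

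If $r_1=R$, this is $O((TY)^{1/2})$. Otherwise $\cY(z_{r_1})=1$. Only subintervals on which the height exceeds $2$ contribute, and their endpoints $r_1<R$ are at least $\log2$ apart. So these add up to $O(T^{1/2})$. We have shown that $\Phi(0)(x)\ll(TY)^{1/2}L$.

\subsection{The discrete and complementary series}
On these components put $\nu=\sqrt{-\cD}$ and $\Phi_\pm=\Phi\pm\nu^{-1}\Phi'$. Then $2\Phi=\Phi_++\Phi_-$, and for $r\leq0$ equation \eqref{ode} gives
\begin{equation}\label{pm}
\begin{aligned}
\Phi_+(r)&=e^{\nu(r-R)}\Phi_+(R)+\int_r^R\nu^{-1}e^{\nu(r-r')}b(r')\,dr',\\
\Phi_-(0)&=e^{\nu r}\Phi_-(r)+\int_r^0\nu^{-1}e^{\nu r'}b(r')\,dr'.
\end{aligned}
\end{equation}

On $\cH_{\mathrm d}$ we have $\nu\geq\frac12$, and no non-zero vector is fixed by all $n_t$. By the mean ergodic theorem, $e^{\nu r}\Phi_-(r)\to0$ in $L^2$ as $r\to-\infty$. Lemma \ref{sob}(ii) then gives
\[
\Phi(0)(x)\ll1+\int_{-\infty}^Re^{(r-|r|)/2}\,dr\ll1+R.
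\]

On $\cH_j$ we have $\nu=s_j-\frac12$. Here we allow any $x\in\GaG$, and use only $\|f\|_{\cS^3}\leq1$. By Lemma \ref{sob}(ii) and \eqref{heights}, $b(r)(x)\ll e^{\nu r}(TY)^{1-s_j}$ for all $r\leq R$. The first line of \eqref{pm} gives
\[
\Phi_+(r)(x)\ll(1+R-r)e^{\nu r}(TY)^{1-s_j}.
\]
The second shows that $e^{\nu r}\Phi_-(r)(x)$ has a limit as $r\to-\infty$, which is within $O((TY)^{1-s_j})$ of $\Phi_-(0)(x)$. Therefore $\lim_{r\to-\infty}e^{\nu r}\Phi(r)(x)$ exists, and differs from $\Phi(0)(x)$ by $O((1+R)(TY)^{1-s_j})$.

Taking $T=1$, we see that
\begin{equation}\label{Psidef}
\Psi_j(f;z):=\lim_{y\to0}y^{s_j-1}\int_{-1}^1f_j(zn_ta_y)\,dt
\end{equation}
exists and is $O(\|f\|_{\cS^3}\cY(z)^{1-s_j})$. For general $T$, the identity $xn_ta_y=xa_Tn_{t/T}a_{y/T}$ shows that the limit is $T^{s_j}\Psi_j(f;xa_T)$. Since $1-s_j<\frac12$, we conclude that
\[
\int_{-T}^Tf_j(xn_t)\,dt=T^{s_j}\Psi_j(f;xa_T)+O\big((TY)^{1/2}\big).
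\]

\subsection{The main term}
Let $\phi_n\in\cH_0$ have weight $2n$. A formula of Lee and Oh \cite{LO}, in the form given in \cite[Section 5]{Ed}, states that for radial $x$,
\[
\phi_n(xn_ta_y)=C_ny^{-\delta}\int_\RR\psi_n\Big(\frac{t-u}y\Big)\,d\mu_x(u),\qquad\psi_n(v)=(1+v^2)^{-\delta}\Big(\frac{v-i}{v+i}\Big)^n,
\]
with $C_n$ independent of $x$. The measure $\mu_x$ has no atoms and integrates $(1+u^2)^{-\delta}$. Dominated convergence gives
\[
T^\delta\Psi_0(\phi_n;xa_T)=C_n\Big(\int_\RR\psi_n\Big)\mu_x(B_T).
\]
By linearity and density, $T^\delta\Psi_0(f;xa_T)=\fm'(f)\mu_x(B_T)$ for a continuous functional $\fm'$ on $\cS^3$. This proves Theorem \ref{main1} with $\fm'$ in place of $\fm$. Dividing by $\mu_x(B_T)$ and using \eqref{shadow} and \eqref{qual}, we find that $\fm'=\fm$ on $C_c^\infty(\GaG)$.\qed

\subsection{Proof of Theorem \ref{main2}}
Choose $h\geq0$ in $C_c^\infty((\frac12,3))$ with $h=2$ on $[1,2]$. The $L^2$-norm of $h(\cY/Y_0)$ tends to zero as $Y_0\to\infty$. Fix real functions in $C_c^\infty(\cM)$ that are dual to a real basis of the finitely many eigenfunctions. For large $Y_0$, subtracting a small combination of these from $h(\cY/Y_0)$ gives an $f\in C_c^\infty(\cM)$ with all $f_j=0$, and with
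\[
f\geq-\tfrac12\ \text{ everywhere},\qquad f\geq\tfrac32\ \text{ where }Y_0\leq\cY\leq2Y_0.
\]

Let $x=\Gamma g$ be radial. The image under $g^{-1}$ of a lift of a cusp region is a disc of some diameter $\ell$, tangent to $\RR$ at some $t_0$. The height of $\zeta\in\mathbb H$ relative to this disc is $\ell\Im\zeta/|\zeta-t_0|^2$. The point $xa_y$ returns to a compact set for arbitrarily large $y$. For such $y$ there is a disc with $\ell y/(t_0^2+y^2)\gg1$. So there are discs with $\ell$ arbitrarily large and $|t_0|\ll\ell$.

Take such a disc, and suppose that $t_0\geq0$; the other case is symmetric. The $t\geq t_0$ with $Y_0\leq\ell/(1+(t-t_0)^2)\leq2Y_0$ form an interval $[T_1,T_2]$, where $T_2-T_1\gg\ell^{1/2}$ and $\ell^{1/2}\ll T_i\ll\ell$. On this interval $f(xn_t)+f(xn_{-t})\geq1$. Hence
\[
\Big|\int_{-T}^Tf(xn_t)\,dt\Big|\gg\ell^{1/2}
\]
for $T=T_1$ or $T=T_2$. The height of $iT$ relative to the disc is $\asymp\ell/T\gg1$, so $T\cY(xa_T)\asymp\ell$.\qed

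\section{Convex Cocompact Groups}\label{schottky}
From now on $\Gamma$ is convex cocompact, and the auxiliary notation of Sections \ref{harmonic}--\ref{proof12} is discarded.

\subsection{Schottky coding}
We refer to \cite[Chapter 15]{Bo} and \cite[Section 2]{BD1} for the coding. After a conjugation, $\Gamma$ is a free group whose generators and their inverses, called \emph{letters}, have the following property. There are disjoint compact intervals $I_a\subset\RR$ such that the letter $a$ maps the complement of the interior of $I_{a^{-1}}$ onto $I_a$.

We identify elements of $\Gamma$ with reduced words. A product of words is understood to involve no cancellation, unless an inverse is displayed. For $w=a_1\cdots a_n$ put $I_w=a_1\cdots a_{n-1}(I_{a_n})$, and call $r(w)=|I_w|$ the \emph{size} of $w$. Write
\begin{equation}\label{mobius}
w(z)=x_w-\frac{e^{-2\theta(w)}}{z-p_w},\qquad x_w\in I_w,\quad p_w\in I_{w^{-1}}.
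\end{equation}
Thus $e^{\theta(w)}$ is the modulus of the lower left entry of $w$. For $0<\tau\leq1$, let $\cZ(\tau)$ be the set of words of size at most $\tau$ that have no proper prefix of size at most $\tau$. We use the following consequences of bounded distortion.
\begin{enumerate}[(a)]
\item We have $r(w)\asymp r(w^{-1})\asymp e^{-2\theta(w)}$ and $r(uv)\asymp r(u)r(v)$. The size decays exponentially with the word length.
\item The intervals $I_w$, $w\in\cZ(\tau)$, are disjoint, cover $\Lambda$, and have length $\asymp\tau$. The set $\Lambda$ is Ahlfors $\delta$-regular and lies in the interior of $\bigcup_aI_a$.
\item There are $O(\tau^{-\delta})$ words $w$ of size $\asymp\tau$. An interval of length $\tau$ meets $I_w$ for $O(1)$ of them.
\end{enumerate}
By (a), a word has $O(1)$ factorizations into a bounded number of words of size $\asymp\tau$.

Matrix multiplication gives $\theta(uv)=\theta(u)+\theta(v)+\log|x_v-p_u|$, and here $|x_v-p_u|\asymp1$. This has two consequences. Since $x_{sv},x_s\in I_s$,
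\begin{equation}\label{local}
\theta(usv)=\theta(us)+\theta(sv)-\theta(s)+O(r(s)).
\end{equation}
For non-empty words $a,a',c,b,b'$,
\begin{gather}\label{cross}
\theta(acb)+\theta(a'cb')-\theta(acb')-\theta(a'cb)=\log|1+Q|,\\
Q=\frac{e^{-2\theta(c)}(p_a-p_{a'})(x_b-x_{b'})}{(x_{cb'}-p_a)(x_{cb}-p_{a'})(x_b-p_c)(x_{b'}-p_c)}.\notag
\end{gather}
Each factor in the denominator has modulus $\asymp1$.

\subsection{The distribution of $\theta$}
We use Bourgain's estimate \cite{Bou} in the following form.

\begin{thm}[{\cite[Proposition 3.2]{BD1}}]\label{bourgain}
For each $\delta_0>0$ there are $k\in\mathbb N$ and $\epsilon_0>0$ with the following property. Let $C\geq1$ and $|\Xi|\geq1$. Let $\zeta_1,\dots,\zeta_k$ be independent random variables in $[1/C,C]$ such that $\PP(\zeta_i\in J)\leq C|J|^{\delta_0}$ for all intervals $J$ with $|\Xi|^{-1}\leq|J|\leq|\Xi|^{-\epsilon_0}$. Then
\[
|\EE\, e^{2\pi i\Xi\zeta_1\cdots\zeta_k}|\ll_{C,\delta_0}|\Xi|^{-\epsilon_0}.
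\]
\end{thm}

In the next two lemmas, the integers $m_0,A,n$ do not depend on the implied constants in the hypotheses. The implied constants in the conclusions may depend on those constants and on these integers.

\begin{lem}\label{spread}
For every $\eta\in(0,1)$ there is an $m_0$, and for every integer $m\geq m_0$ there is an $A$, with the following property. Let $v_1,\dots,v_A$ be independent random words of size $\asymp\varrho<1$, none of which takes any value with probability greater than $\varrho^\eta$. Let $u,s$ be fixed words, possibly empty, such that $uv_1\cdots v_As$ is always reduced. Then for every interval $J$ of length $\varrho^m$,
\[
\PP\big(\theta(uv_1\cdots v_As)\in J\big)\ll\varrho^{m-m_0}.
\]
\end{lem}
\begin{proof}
We may assume that $\varrho$ is small. Call the $v_i$ \emph{blocks}. In the first two steps, $\theta$ is evaluated on a run of consecutive blocks with arbitrary fixed words on either side. Blocks that are not mentioned are conditioned on.

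\emph{Step 1: for a run of at least $e'$ blocks,}
\begin{equation}\label{frostman}
\PP(\theta\in J)\ll|J|^{\eta/24}\qquad\text{if }\varrho^{e'+1}\leq|J|\leq\varrho^4.
\end{equation}
Choose $l\geq1$ with $\varrho^{2l+4}<|J|\leq\varrho^{2l+2}$. Then $2l+1\leq e'$. Write the word as $acb$, where $c$ is one fixed block, $a$ ends with $l$ random blocks, and $b$ begins with $l$ random blocks. Let $a',b'$ be independent copies of $a,b$. If $v$ is the product of the random blocks of $a$, then $p_a\in I_{v^{-1}}$; there is a similar statement for $x_b$. So (c) gives
\begin{equation}\label{close}
\PP\big(\min\{|p_a-p_{a'}|,|x_b-x_{b'}|\}\leq\varrho^l\big)\ll\varrho^{\eta l}.
\end{equation}
By two applications of Cauchy--Schwarz, $\PP(\theta\in J)^4$ is at most the probability that all four values of $\theta$ in \eqref{cross} lie in $J$. That event forces $|Q|\ll\varrho^{2l+2}$, so it is contained in the event in \eqref{close}. Hence $\PP(\theta\in J)\ll\varrho^{\eta l/4}\leq|J|^{\eta/24}$.

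\emph{Step 2.} Take $k,\epsilon_0$ from Theorem \ref{bourgain} with $\delta_0=\eta/24$. Put $e_0=\lceil5/\epsilon_0\rceil$, $e'=e_0+4$ and $m_0=(2k+2)e'$. We claim that for a run of $m$ blocks,
\begin{equation}\label{decay}
|\EE\,e^{i\xi\theta}|\ll\varrho^{\eta/4}\qquad\text{if }\varrho^{-m_0}\leq|\xi|\leq\varrho^{-m}.
\end{equation}
Choose $j$ with $\varrho^{-e_0-2}\leq|\xi|\varrho^j<\varrho^{-e_0-3}$. Then $(2k+1)e'\leq j\leq m-2$. Write the word as $acb$, where $c$ consists of $j$ random blocks, $a$ ends with one random block, and $b$ begins with one. By Jensen's inequality, Cauchy--Schwarz and \eqref{cross},
\[
|\EE\,e^{i\xi\theta}|^4\leq\EE_{a,a',b,b'}\big|\EE_c\,e^{i\xi\log|1+Q|}\big|.
\]
By \eqref{close}, at a cost $O(\varrho^\eta)$ we may fix $a,a',b,b'$ with $|p_a-p_{a'}|>\varrho$ and $|x_b-x_{b'}|>\varrho$.

Write $c=s_0c_1s_1\cdots c_ks_k$, where every factor has at least $e'$ blocks, and condition on the $s_i$. Let $\zeta_i$ be $e^{-2\theta(s_{i-1}c_is_i)}$, multiplied by a fixed power of $\varrho$ so that $\zeta_i\asymp1$. The $\zeta_i$ are independent. As the $c_i$ vary, the denominator of $Q$ changes by a factor $1+O(\varrho^{e'})$. Together with \eqref{local}, this gives
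\[
\xi Q=2\pi\Xi\,\zeta_1\cdots\zeta_k\,(1+O(\varrho^{e'})),\qquad\varrho^{-e_0}\ll|\Xi|\ll\varrho^{-e_0-3},
\]
where $\Xi$ does not depend on the $c_i$. Since $|Q|\ll\varrho^{e'}$, we obtain $\xi\log|1+Q|=2\pi\Xi\zeta_1\cdots\zeta_k+O(\varrho)$. By \eqref{frostman}, Theorem \ref{bourgain} applies, and it bounds the average over the $c_i$ by $O(\varrho)$. This proves \eqref{decay}.

\emph{Step 3.} Let $M=\lceil4m/\eta\rceil$ and $A=3mM+2m$. Write $v_1\cdots v_A=s_0c_1s_1\cdots c_Ms_M$, with $m$ blocks in each $c_i$ and $2m$ blocks in each $s_i$. Condition on the $s_i$. By \eqref{local},
\[
\theta(uv_1\cdots v_As)=\text{const}+\sum_{i=1}^M\theta(s_{i-1}c_is_i)+O(\varrho^{2m}).
\]
The summands are independent. By \eqref{decay}, the characteristic function $\phi$ of the left side is $O(\varrho^m)$ for $\varrho^{-m_0}\leq|\xi|\leq\varrho^{-m}$. Majorizing $\one_J$ by a Fej\'er kernel, we get
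\[
\PP(\theta\in J)\ll\varrho^m\int_{|\xi|\leq\varrho^{-m}}|\phi(\xi)|\,d\xi\ll\varrho^{m-m_0}.\qedhere
\]
\end{proof}

We deduce that very few words can keep $\theta$ in a small set at all positions and all scales. The set is allowed to depend on the most recent letters.

\begin{lem}\label{count}
For all $\beta,\eta\in(0,1)$ there is an $n$ with the following property. Let $u_0$ be a non-empty word and $0<\rho<1$. For all $1\leq m\leq i\leq n-m$ and all words $s$, let $B(i,m,s)\subset\RR$ be a union of $O(\rho^{-(1-\beta)m})$ intervals of length $\rho^m$. Then there are $O(\rho^{-2\eta n})$ reduced words $u_0w_1\cdots w_n$ with all $r(w_i)\asymp\rho$ that satisfy
\begin{equation}\label{alwaysbad}
\theta(u_0w_1\cdots w_i)\in B(i,m,w_{i-m+1}\cdots w_i)\qquad\text{for all }1\leq m\leq i\leq n-m.
\end{equation}
\end{lem}
\begin{proof}
Apply Lemma \ref{spread} with $m=\lceil(m_0+1)/\beta\rceil$, and put $W=(m+2)(A+m)$. The integer $n$ will be a power of $W$. For $q\mid n$, let $\cN(q)$ be the maximum, over $a\in q\ZZ$, of the number of words $w_{a+1}\cdots w_{a+q}$ that occur in solutions of \eqref{alwaysbad}. We claim that if $Wq\mid n$ and $h\geq2\eta$, then
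\begin{equation}\label{descent}
\cN(q)\ll\rho^{-hq}\quad\Longrightarrow\quad\cN(Wq)\ll\rho^{-(h-\eta/W)Wq}.
\end{equation}
Since $\cN(1)\ll\rho^{-1}$, the exponent falls below $2\eta$ after a number of steps depending only on $W$ and $\eta$. This determines $n$ and proves the lemma.

To prove \eqref{descent}, fix a window $(a,a+Wq]$ and put $\varrho=\rho^q$. Write its content as $v_1\cdots v_W$, where each $v_j$ is a product of $q$ of the $w_i$. Then $v_j$ lies in a set $S_j$ with $\#S_j\ll\varrho^{-h}$. We need to show that there are $O(\varrho^{\eta-hW})$ possibilities for $(v_1,\dots,v_W)$.

Splitting into $O(1)$ cases, we fix the first and last letters of each $v_j$. All products from $S_1\times\dots\times S_W$ are then reduced. If some $\#S_j\leq\varrho^{-\eta}$, the bound holds because $h\geq2\eta$. Otherwise, let the $v_j$ be independent and uniform in the $S_j$, so that Lemma \ref{spread} applies.

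By \eqref{local} with $s=v_1\cdots v_m$, each solution has a $\theta_0\in\varrho^m\ZZ$ such that
\[
\theta(u_0w_1\cdots w_av_1\cdots v_j)=\theta_0+\theta(v_1\cdots v_j)+O(\varrho^m)\qquad(m\leq j\leq W).
\]
By (a), $\theta_0$ lies in a fixed interval of bounded length, so it takes $O(\varrho^{-m})$ values. Fix one of them. For $j=l(A+m)$ with $1\leq l\leq m+1$, condition \eqref{alwaysbad} places $\theta_0+\theta(v_1\cdots v_j)$ within $O(\varrho^m)$ of
\[
B(a+jq,\,mq,\,v_{j-m+1}\cdots v_j).
\]
Condition on $v_1,\dots,v_{j-m-A}$ and on $v_{j-m+1},\dots,v_j$. This determines the displayed set, and also the events for smaller $l$. By Lemma \ref{spread}, the event for $l$ has conditional probability $\ll\varrho^{\beta m-m_0}\leq\varrho$. So all $m+1$ events hold with probability $O(\varrho^{m+1})$. Summing over $\theta_0$ leaves $O(\varrho^{1-hW})$ possibilities.
\end{proof}

\section{An Uncertainty Principle for the Limit Set}
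\subsection{The statement}
Fix $C_0\geq1$. A set $Y\subset\RR$ is \emph{thin} if, for every interval $J$ and every $0<l\leq|J|$, the set $Y\cap J$ can be covered by $C_0(|J|/l)^\delta$ intervals of length $l$. Subsets and affine images of thin sets are thin.

A \emph{pair of size $R\geq1$} consists of a finite family $X$ in a translate of $\Lambda$ and a finite thin family $Y$ such that, for some $\tau\in(0,1]$:
\begin{itemize}
\item $\diam X\ll\tau$, and each interval of length $\tau/R$ contains $O(1)$ members of $X$;
\item $\diam Y\ll R/\tau$, and each interval of length $1/\tau$ contains $O(1)$ members of $Y$.
\end{itemize}
Both families then have $O(R^\delta)$ members. The \emph{matrix of the pair} is
\[
F=R^{-\delta/2}\big(e^{ixy}\big)_{x\in X,\,y\in Y}.
\]

\begin{prop}\label{fup}
For every $\epsilon>0$, the matrix of a pair of size $R$ has operator norm $O_\epsilon(R^\epsilon)$.
\end{prop}

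Fix $p\geq4$ and let $\|\cdot\|_p$ be the Schatten norm. We identify a function $f$ on the columns with a diagonal matrix, so that $Ff$ is a matrix and $\|f\|_p$ is the $\ell^p$-norm.

Call a pair \emph{strict} if $X$ is $\tau/R$-separated with $\diam X\leq\tau$, and $Y$ is $1/\tau$-separated with $\diam Y\leq R/\tau$. Let $\cK(R)$ be the least constant such that
\[
\|Ff\|_p\leq\cK(R)\|f\|_p
\]
for all strict pairs of size $R$ and all $f$. Every pair splits into $O(1)$ strict pairs, so it satisfies the same inequality up to a constant. Put
\[
\omega=\limsup_{R\to\infty}\frac{\log\cK(R)}{\log R}\leq\frac\delta2.
\]
We shall prove that $\omega\leq0$. Then $\|F\|\leq\|F\|_p\ll R^{\epsilon+\delta/p}$, and Proposition \ref{fup} follows on taking $p$ large.

\emph{For the rest of this section, suppose that $\omega>0$.} We write $A\lesssim B$ if $A\ll_\epsilon R^\epsilon B$ for every $\epsilon>0$, where $R$ is the size of the pair under consideration.

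\subsection{Matrix inequalities}
Suppose that the rows and columns of a matrix are assigned points $a_x$ and $b_y$ in two fixed Euclidean boxes. Let $\phi$ be smooth on a fixed neighbourhood of the product of the boxes, with uniform bounds on each derivative. Multiplying the entries by $\phi(a_x,b_y)$ increases any Schatten norm by at most a bounded factor. To see this, cut off $\phi$ and expand it in a Fourier series.

Two matrices are \emph{equivalent} if they differ by such a multiplier of modulus one and by diagonal unitaries. If $F$ and $F'$ are equivalent, then $\|Ff\|_p\asymp\|F'f\|_p$. For example, we may add to the phase a bounded number of terms $a_xb_y$ with $a_x,b_y=O(1)$. In a pair, we may therefore move each row by $O(\tau/R)$, or dilate $Y$ by $1+O(1/R)$.

We use the Araki--Lieb--Thirring inequality \cite{Ar}:
\begin{equation}\label{alt}
\tr(BAB)^{rq}\leq\tr(B^rA^rB^r)^q\qquad(A,B\geq0,\ r\geq1,\ q>0).
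\end{equation}
The next lemma is a form of the data processing inequality, and its proof follows Beigi \cite{Be}.

\begin{lem}\label{dpi}
Let $B$ be an operator on $\ell^2(U\times V)$, with $U,V$ finite, such that $B^*B$ is block diagonal in the coordinate $u$. Let $W\geq0$ be block diagonal in the coordinate $v$. Define $f\geq0$ by letting $f^p$ be the diagonal of $W^p$. Then $\|BW\|_p\leq\|Bf\|_p$.
\end{lem}
\begin{proof}
By continuity we may assume that $W>0$. Consider the analytic family
\[
M(z)=|Bf|^{pz/2}f^{-pz/2}W^{pz/2},\qquad0\leq\Re z\leq1.
\]
On $\Re z=0$ its operator norm is at most one. On $\Re z=1$,
\[
\|M(z)\|_2^2=\tr\big(|Bf|^p\cdot f^{-pz/2}W^pf^{-p\bar z/2}\big)=\tr|Bf|^p.
\]
Indeed, the first factor is block diagonal in $u$ and the second in $v$. So only diagonal entries contribute, and those of the second factor equal one. Interpolation gives $\|BW\|_p=\|M(2/p)\|_p\leq\|Bf\|_p$.
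\end{proof}

\begin{lem}\label{peel}
Suppose that each subset $E$ of a finite set $Y$ carries a function $d_E\geq0$ with $\sum_{y\in E}d_E(y)\leq D\,\#E$. Then there is a chain $Y=E_0\supset E_1\supset\dots\supset\emptyset$, of length $O(\log(2+\#Y))$, such that $d_{E_j}\leq2D$ on $E_j\setminus E_{j+1}$.
\end{lem}
\begin{proof}
The set $E_{j+1}=\{y\in E_j:d_{E_j}(y)>2D\}$ contains at most half of $E_j$.
\end{proof}

\subsection{Averaging over dilations}
In a pair of size $S$, call two rows \emph{near} if $|x-x'|\leq\tau S^{-1/2}$, and two columns \emph{near} if $|y-y'|\leq S^{1/2}/\tau$. If $M=F^*F$ or $M=FF^*$, then the sum of the squared moduli of all entries of $M^{p/4}$ is $\|F\|_p^p\lesssim S^{p\omega}\#Y$. The near entries satisfy a better bound.

\begin{lem}\label{near}
For $M=F^*F$ and for $M=FF^*$,
\[
\sum_{a,a'\ \mathrm{near}}|M^{p/4}(a,a')|^2\lesssim S^{(p-1)\omega}\,\#Y.
\]
\end{lem}
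\begin{proof}
Put $q=p/2$ and $q'=q/(q-1)$. Take two staggered grids of intervals whose length is twice the nearness threshold, so that any two near indices lie in a common interval. Let $\Pi_k$ be the corresponding coordinate projections. Writing $M^{q/2}=M^{1/2}M^{(q-1)/2}$ and applying H\"older's inequality, we get
\begin{align*}
\sum_k\|\Pi_kM^{q/2}\Pi_k\|_2^2&\leq\sum_k\|\Pi_kM\Pi_k\|_q\,\|\Pi_kM^{q-1}\Pi_k\|_{q'}\\
&\ll\Big(\sum_k\|\Pi_kM\Pi_k\|_q^q\Big)^{1/q}(\tr M^q)^{1/q'}.
\end{align*}
The last step uses that passing to diagonal blocks does not increase a Schatten norm. It is therefore enough to show that
\begin{equation}\label{compress}
\sum_k\|\Pi_kM\Pi_k\|_q^q\lesssim S^{q\omega}\,\#Y.
\end{equation}

Let $M=F^*F$, and let $Y_k$ be the columns selected by $\Pi_k$. Split $X$ into $O(S^{\delta/2})$ classes, each having $O(1)$ members in any interval of length $\tau S^{-1/2}$. Each class forms with $Y_k$ a pair of size $S^{1/2}$, with matrix $F_c$ say. Then $\Pi_kM\Pi_k=S^{-\delta/2}\sum_cF_c^*F_c$. Hence $\|\Pi_kM\Pi_k\|_q\lesssim S^\omega(\#Y_k)^{1/q}$, and \eqref{compress} follows.

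Now let $M=FF^*$. Split $Y$ into $O(S^{\delta/2})$ classes $Y_c$, each having $O(1)$ members in any interval of length $S^{1/2}/\tau$. Each class forms a pair of size $S^{1/2}$ with the rows selected by $\Pi_k$. In the same way, and by concavity,
\[
\|\Pi_kM\Pi_k\|_q\lesssim S^{\omega-\delta/2}\sum_c(\#Y_c)^{1/q}\ll S^\omega(S^{-\delta/2}\#Y)^{1/q}.
\]
Only $O(S^{\delta/2})$ of the $\Pi_k$ are non-zero, so \eqref{compress} follows again.
\end{proof}

For a pair of size $R$, put $F_t=R^{-\delta/2}(e^{itxy})$, where $t$ ranges over a fixed compact subinterval of $(0,\infty)$.

\begin{lem}\label{average}
We have $\int\|F_t\|_p^p\,dt\lesssim R^{(p-\frac12)\omega}\,\#Y$.
\end{lem}
\begin{proof}
Put $S=R^{1/2}$. It suffices to bound the average over $t=t_0+\vartheta$, $|\vartheta|\leq1/S$, for each $t_0$. Translate so that $|x|\ll\tau$ and $|y|\ll R/\tau$. Partition $X$ by a grid of mesh $\tau/S$, and $Y$ by a grid of mesh $S/\tau$. Choose a representative in each class, and denote those of $x$ and $y$ by $\bar x$ and $\bar y$. Up to three bounded product terms,
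\[
txy=t_0x\bar y+\vartheta\bar x\bar y+t_0\bar x(y-\bar y).
\]
So $F_t$ is equivalent to a product $BD_\vartheta A$, where the intermediate space is indexed by the pairs $(\bar x,\bar y)$, and
\begin{gather*}
A=\bigoplus_{\bar y}S^{-\delta/2}\big(e^{it_0\bar x(y-\bar y)}\big)_{\bar x,y},\qquad D_\vartheta=\operatorname{diag}(e^{i\vartheta\bar x\bar y}),\\
B=\bigoplus_{\bar x}B_{\bar x},\qquad B_{\bar x}=S^{-\delta/2}\big(e^{it_0x\bar y}\big)_{x,\bar y}.
\end{gather*}
Every block of $A$ and of $B$ is the matrix of a pair of size $S$.

For each $\bar x$, apply Lemma \ref{peel} to the columns of $B_{\bar x}$, with $P=|B_{\bar x}\one_E|^{p/2}$ and
\[
d_E(\bar y)=\sum_{\bar y'}|P(\bar y,\bar y')|^2+S^\omega\sum_{\bar y'\text{ near }\bar y}|P(\bar y,\bar y')|^2.
\]
By Lemma \ref{near}, we may take $D\lesssim S^{p\omega}$. This writes $B$ as a sum of $O(\log 2R)$ operators $B'\Pi$. Here $B'=\bigoplus_{\bar x}B_{\bar x}\one_{E_j(\bar x)}$, and $\Pi$ projects onto the coordinates with $\bar y\in E_j(\bar x)\setminus E_{j+1}(\bar x)$.

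Fix one summand. Put $P=|B'|^{p/2}=\bigoplus_{\bar x}P_{\bar x}$ and $Q=(\Pi AA^*\Pi)^{p/4}=\bigoplus_{\bar y}Q_{\bar y}$. For every coordinate $(\bar x,\bar y)$ in the range of $\Pi$,
\begin{equation}\label{Pbd}
\sum_{\bar y'}|P_{\bar x}(\bar y,\bar y')|^2\lesssim S^{p\omega},\qquad\sum_{\bar y'\text{ near }\bar y}|P_{\bar x}(\bar y,\bar y')|^2\lesssim S^{(p-1)\omega}.
\end{equation}
The matrix $Q$ is supported on these coordinates. The blocks of $\Pi A$ are again matrices of pairs of size $S$, so Lemma \ref{near} gives
\begin{equation}\label{Qbd}
\begin{aligned}
\sum_{\bar y}\sum_{\bar x,\bar x'}|Q_{\bar y}(\bar x,\bar x')|^2&\lesssim S^{p\omega}\#Y,\\
\sum_{\bar y}\sum_{\bar x,\bar x'\text{ near}}|Q_{\bar y}(\bar x,\bar x')|^2&\lesssim S^{(p-1)\omega}\#Y.
\end{aligned}
\end{equation}
By \eqref{alt} with $r=p/4$ and $q=2$,
\begin{align*}
\|B'\Pi D_\vartheta A\|_p^p&\leq\tr(PD_\vartheta QD_\vartheta^*)^2\\
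&=\sum P_{\bar x}(\bar y,\bar y')Q_{\bar y'}(\bar x,\bar x')P_{\bar x'}(\bar y',\bar y)Q_{\bar y}(\bar x',\bar x)\,e^{-i\vartheta(\bar x-\bar x')(\bar y-\bar y')}.
\end{align*}
This trace is non-negative for all real $\vartheta$. Integrate it against $S\psi(S\vartheta)\,d\vartheta$, where $\psi\geq\one_{[-1,1]}$ is integrable and $\widehat\psi$ has sufficiently small support. Only terms with $t_0|\bar x-\bar x'||\bar y-\bar y'|\leq S$ survive. In each of these, either $|\bar x-\bar x'|\leq\tau S^{-1/2}$ or $t_0|\bar y-\bar y'|\leq S^{3/2}/\tau$. That is, $\bar x,\bar x'$ are near as rows of $A$, or $\bar y,\bar y'$ are near as columns of $B$.

Using $2|ab|\leq|a|^2+|b|^2$ and symmetry, the integral is bounded by a constant times
\[
\sum_{\bar x,\bar x'\text{ near, or }\bar y,\bar y'\text{ near}}|P_{\bar x}(\bar y,\bar y')|^2\,|Q_{\bar y}(\bar x,\bar x')|^2.
\]
By \eqref{Pbd} and \eqref{Qbd}, this is $\lesssim S^{(2p-1)\omega}\#Y$.
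\end{proof}

We next make the exceptional dilations independent of the weight $f$. Put $\beta=\omega/5$.

\begin{lem}\label{except}
For every pair of size $R$ there are sets $B_y\subset\RR$, $y\in Y$, each a union of $O(R^{1-\beta})$ intervals of length $1/R$, such that
\[
\|F_tf\|_p^p\lesssim R^{(p-\frac14)\omega}\|f\|_p^p
\]
whenever $f$ is supported on $\{y:\log t\notin B_y\}$.
\end{lem}
\begin{proof}
Changing $t$ by $O(1/R)$ gives an equivalent matrix. So we need only consider $t$ with $\log t\in R^{-1}\ZZ$, and Lemma \ref{average} also holds for the average over this grid. For $E\subset Y$, let $d_E(y)$ be the grid average of the diagonal entry $|F_t\one_E|^p(y,y)$. Lemma \ref{average} for the pair $(X,E)$ allows us to apply Lemma \ref{peel} with $D\lesssim R^{(p-1/2)\omega}$.

For $y\in E_j\setminus E_{j+1}$, let $B_y$ be the union of the intervals $[\log t,\log t+1/R)$ over the grid points with
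\[
|F_t\one_{E_j}|^p(y,y)>R^{(p-\frac14)\omega}.
\]
By Markov's inequality there are $\lesssim R^{1-\omega/4}$ such points. If $f$ is supported in $E_j\setminus E_{j+1}$, then \eqref{alt} with $r=p/2$ and $q=1$ gives
\[
\|F_tf\|_p^p\leq\sum_y|f(y)|^p\,|F_t\one_{E_j}|^p(y,y).
\]
The lemma follows from the triangle inequality over the $O(\log2R)$ values of $j$.
\end{proof}

\subsection{Proof of Proposition \ref{fup}}
Take $n$ from Lemma \ref{count}, with $\beta$ as above and $\eta=\omega/2$. Consider a strict pair of large size $R$, with $X\subset\Lambda$ and $Y\subset[0,R/\tau]$. Put $\rho=R^{-1/n}$.

\emph{Step 1: factorization.} After splitting $X$ into $O(1)$ parts, we may assume that $X\subset I_{u_0}$ with $u_0\in\cZ(\tau)$. Let $U_i$ be the set of words in $\cZ(\tau\rho^i)$ that extend $u_0$. An element of $U_n$ has prefixes $u_i=u_0w_1\cdots w_i\in U_i$, where $r(w_i)\asymp\rho$. Choose a point $\hat u\in\Lambda\cap I_u$ for each word $u$. By moving and adding rows, we reduce to the case $X=\{\hat u:u\in U_n\}$.

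Let $V_0$ be the partition of $Y$ into points, and let $V_n=\{Y\}$. For $0<i<n$, let $V_i$ be the partition of $Y$ by dyadic intervals of length $\asymp1/(\tau\rho^i)$. Choose a point $\hat v$ in each class $v$.

Define $T_i:\ell^2(U_{i-1}\times V_{i-1})\to\ell^2(U_i\times V_i)$ as follows. Its entry from $(u,v)$ to $(u',v')$ is $\rho^{\delta/2}\exp(\sqrt{-1}\,(\hat u'-\hat u)\hat v)$ if $u'$ extends $u$ and $v\subset v'$, and is zero otherwise. Write $T_{j,i}=T_j\cdots T_{i+1}$.

The operator $T_{j,i}$ is a direct sum of blocks indexed by $(u,v')\in U_i\times V_j$. The rows of a block are the $u_j\in U_j$ extending $u$, and its columns are the $v_i\in V_i$ contained in $v'$. Each entry comes from a single path $(u_l,v_l)_{i\leq l\leq j}$, and its phase is
\[
\sum_{i<l\leq j}(\hat u_l-\hat u_{l-1})\hat v_{l-1}=(\hat u_j-\hat u)\hat v_i+\sum_{i<l\leq j}(\hat u_l-\hat u_{l-1})(\hat v_{l-1}-\hat v_i).
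\]
The last sum consists of bounded product terms. So the block is equivalent to the matrix of the pair $(\{\hat u_j\},\{\hat v_i\})$, which has size $\rho^{i-j}$. In particular, $T_{n,0}$ is equivalent to $F$, and
\begin{equation}\label{trivial}
\|T_{j,i}f\|_p\lesssim\rho^{-(j-i)\omega}\|f\|_p.
\end{equation}

For $f$ on $U_i\times V_i$, put $W=|(T_{j,i}f)^*|$. Define $f^{[j]}\geq0$ on $U_j\times V_j$ by letting $(f^{[j]})^p$ be the diagonal of $W^p$. The operator $W$ is block diagonal in $V_j$, and $T_{n,j}^*T_{n,j}$ is block diagonal in $U_j$. Lemma \ref{dpi} therefore gives
\begin{equation}\label{push}
\|T_{n,i}f\|_p\leq\|T_{n,j}f^{[j]}\|_p,\qquad\|f^{[j]}\|_p=\|T_{j,i}f\|_p.
\end{equation}
For $j=i+1$ there is also a pointwise bound. If $u'\in U_{i+1}$ extends $u\in U_i$, then
\begin{equation}\label{atom}
f^{[i+1]}(u',v')^p\lesssim\rho^{-(p-2)\omega}\sum_{v\subset v'}|f(u,v)|^p.
\end{equation}
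To see this, restrict $f$ and $W$ to the block $(u,v')$. We have $W^p\leq\|W\|^{p-2}W^2$ and $\|W\|\lesssim\rho^{-\omega}\|f\|_p$. The diagonal entries of $W^2$ equal $\rho^\delta\|f\|_2^2$, which is $O(\|f\|_p^2)$ because the block has $O(\rho^{-\delta})$ columns.

\emph{Step 2: good positions.} Let $1\leq m\leq i\leq n-m$. Consider the block $(u,v')$ of $T_{i+m,i}$, and let $s=w_{i-m+1}\cdots w_i$ be the corresponding suffix of $u$. To a row $u'$ associate the point $x'=su^{-1}(\hat u')\in\Lambda\cap I_s$.

Both $p_u$ and $p_s$ lie in $I_{s^{-1}}$, which has length $O(\rho^m)$. The point $u^{-1}(\hat u')$ is at distance $\asymp1$ from them. So \eqref{mobius} gives
\[
\hat u'=x_u+t\,\tau\rho^{i-m}(x'-x_s)+O(\tau\rho^{i+m}),\qquad t=\frac{e^{2\theta(s)-2\theta(u)}}{\tau\rho^{i-m}}\asymp1.
\]
Fix a maximal $\rho^{2m}$-separated subset $X_s$ of $\Lambda\cap I_s$. Move each $x'$ to a nearest point of $X_s$; each point of $X_s$ is used $O(1)$ times. It follows that our block, multiplied by $f$, has norm $O(\|F_tf\|_p)$, where $F_t$ belongs to the pair
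\[
\big(X_s,\ \{\tau\rho^{i-m}\hat v:v\in V_i,\ v\subset v'\}\big)
\]
of size $\rho^{-m}$. This pair depends on $u$ only through $s$.

Apply Lemma \ref{except} to this pair, and express $\log t$ in terms of $\theta(u)$. For each $v\in V_i$ we obtain a set $B(i,m,s,v)$, which is a union of $O(\rho^{-(1-\beta)m})$ intervals of length $\rho^m$. Call $(u,v)\in U_i\times V_i$ \emph{$m$-good} if $\theta(u)\notin B(i,m,s,v)$. If $f$ is supported on $m$-good pairs, then
\[
\|T_{i+m,i}f\|_p^p\lesssim\rho^{-m(p-\frac14)\omega}\|f\|_p^p.
\]
By \eqref{push} and \eqref{trivial}, such an $f$ satisfies
\begin{equation}\label{gain}
\|T_{n,i}f\|_p^p\lesssim\rho^{\omega/4}\rho^{-(n-i)p\omega}\|f\|_p^p.
\end{equation}
Call $(u,v)$ \emph{bad} if it is not $m$-good for any $m$ with $1\leq m\leq\min\{i,n-i\}$.

\emph{Step 3: conclusion.} Let $f_0\geq0$ be a function on $Y=U_0\times V_0$ with $\|f_0\|_p=1$. Define
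\[
f_{i+1}=(f_i\one_{\mathrm{bad}})^{[i+1]}\qquad(0\leq i<n).
\]
By \eqref{trivial} and \eqref{push}, $\|f_i\|_p\lesssim\rho^{-i\omega}$. At each stage, split $f_i$ into its bad part and at most $n$ parts, each supported on $m$-good pairs for one $m$. Apply \eqref{push} to the bad part and \eqref{gain} to the others. This gives
\[
\|T_{n,0}f_0\|_p^p\lesssim\rho^{\omega/4}R^{p\omega}+\|f_n\|_p^p.
\]
For $y\in Y$, let $v_i(y)\in V_i$ be the class containing $y$. Iterating \eqref{atom}, we find that
\[
\|f_n\|_p^p\lesssim R^{(p-2)\omega}\sum_{y\in Y}f_0(y)^p\,\#\{u_n\in U_n:(u_i,v_i(y))\text{ is bad for all }i<n\}.
\]
For fixed $y$, the words counted here satisfy \eqref{alwaysbad} with the sets $B(i,m,s,v_i(y))$. By Lemma \ref{count}, there are $O(R^\omega)$ of them.

We conclude that $\cK(R)^p\lesssim R^{p\omega-\omega/(4n)}$. This contradicts the definition of $\omega$, so $\omega\leq0$.\qed

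\section{The Transfer Operator}\label{transfer}
Let $I=\bigcup_aI_a$. For $z\in I_b$, write $w\to z$ if the word $w$ does not end in $b^{-1}$; this includes the empty word. On $C^1(I)$ define
\[
\cL_s\phi(z)=\sum_{\text{letters }a\to z}a'(z)^s\phi(az).
\]
For $\Re s>\delta$ we have $(1-\cL_s)^{-1}\phi(z)=\sum_{w\to z}w'(z)^s\phi(wz)$.

We recall why $(1-\cL_s)^{-1}$ is meromorphic in $\Re s>0$, with polar parts of finite rank, and with poles exactly at the zeros of $Z$. The sum of $r(w)^{1+\Re s}$ over the words of length $n$ tends to zero as $n\to\infty$. By Hennion's theorem \cite{He}, $\cL_s$ therefore has essential spectral radius less than one. So $1-\cL_s$ is an analytic family of Fredholm operators of index zero.

On holomorphic $L^2$ functions in the discs with diameters $I_a$, one has $\det(1-\cL_s)=Z(s)$ \cite[Chapter 15]{Bo}, and $\cL_s$ maps these functions into $C^1(I)$. If $Z(s)=0$, then $1-\cL_s$ thus has a kernel in $C^1(I)$. If $Z(s)\neq0$, its range contains all piecewise polynomials, so it is invertible. Finally, by the Ruelle--Perron--Frobenius theorem, the pole at $\delta$ is simple and $\ker(1-\cL_\delta)$ is one-dimensional.

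\begin{lem}\label{hyp}
Let $h$ be small and $|t|\asymp1/h$. Let $\{z\}$ and $\{p\}$ be finite families in two different intervals $I_b$. Suppose that both lie within $O(h)$ of $\Lambda$ and have $O(1)$ members in each interval of length $h$. Then the matrix $(|z-p|^{it})$ has operator norm $O_\epsilon(h^{-\delta/2-\epsilon})$.
\end{lem}
\begin{proof}
Moving the points into $\Lambda$ gives an equivalent matrix. Partition both families by a grid of mesh $h^{1/2}$, and choose representatives $\bar z,\bar p$. By Taylor's formula, $t\log|z-p|$ differs from
\[
\frac{t(z-\bar z)}{\bar z-\bar p}+t\log|\bar z-\bar p|-\frac{t(p-\bar p)}{\bar z-\bar p}
\]
by a uniformly smooth function of $\bar z$, $h^{-1/2}(z-\bar z)$, $\bar p$ and $h^{-1/2}(p-\bar p)$. So the matrix is equivalent to a product of three operators through the space indexed by $(\bar z,\bar p)$, one for each term. The middle one is a diagonal unitary.

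The left one is a direct sum over $\bar z$. Each block is $h^{-\delta/4}$ times the matrix of the pair $(\{z-\bar z\},\{t/(\bar z-\bar p)\})$, which has $R=h^{-1/2}$ and $\tau=h^{1/2}$. Its second family is thin for a suitable $C_0$, being a dilate of a bi-Lipschitz image of a subset of $\Lambda$. The right one is the transpose of an operator of the same kind. Proposition \ref{fup} bounds each of the two by $O(h^{-\delta/4-\epsilon/2})$.
\end{proof}

\begin{prop}\label{resolvent}
Let $\sigma>\frac\delta2$. If $\sigma\leq\Re s\leq1$ and $|\Im s|$ is sufficiently large, then $1-\cL_s$ is invertible on $C^1(I)$, and
\[
\|(1-\cL_s)^{-1}\phi\|_\infty\ll_\sigma|s|\,\|\phi\|_\infty+\|\phi'\|_\infty.
\]
\end{prop}
\begin{proof}
Put $h=1/|\Im s|$ and $\cZ=\{w:w^{-1}\in\cZ(h)\}$. Let $\cZ_0$ consist of the empty word and the $w$ with $r(w^{-1})>h$. Let $M\phi(z)$ and $N\phi(z)$ be the sums of $w'(z)^s\phi(wz)$ over the $w\to z$ in $\cZ$ and in $\cZ_0$, respectively. Prefixing a letter to the words of $\cZ_0$ produces each non-empty word of $\cZ_0\cup\cZ$ exactly once. Hence
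\[
N(1-\cL_s)=1-M.
\]
Define a seminorm by
\[
\|\phi\|_*^2=\sum_{w\in\cZ}c_w^2,\qquad c_w=\sup_{I_w}\big(|\phi|+h|\phi'|\big).
\]
We have $\#\cZ\ll h^{-\delta}$, and the sum of $r(w)^\sigma$ over the non-empty words of $\cZ_0$ is $O(h^{-\delta/2})$. Therefore
\begin{equation}\label{easy}
\begin{aligned}
\|M\phi\|_\infty+h\|(M\phi)'\|_\infty&\ll h^{\sigma-\delta/2}\|\phi\|_*,\\
\|N\phi\|_\infty+\|N\phi\|_*&\ll h^{-\delta}\big(\|\phi\|_\infty+h\|\phi'\|_\infty\big).
\end{aligned}
\end{equation}
We claim that
\begin{equation}\label{contract}
\|M\phi\|_*\ll_\epsilon h^{\sigma-\delta/2-\epsilon}\|\phi\|_*.
\end{equation}

Choose arbitrary points $z_v\in I_v$, $v\in\cZ$. We must bound the $\ell^2$-norms of $M\phi(z_v)$ and $h(M\phi)'(z_v)$. We may restrict to $z_v$ in one interval $I_b$, and to words $w$ with a fixed last letter other than $b^{-1}$. Let $z_0$ be the left endpoint of $I_b$. For $z\in I_b$,
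\[
w'(z)^s=e^{-2s\theta(w)}|z-p_w|^{-2s},\qquad\phi(wz)=\phi(wz_0)+\int_{I_b}\one_{\zeta\leq z}\,(\phi\circ w)'(\zeta)\,d\zeta.
\]
Here $|e^{-2s\theta(w)}|\ll h^\sigma$, and both $\phi(wz_0)$ and $(\phi\circ w)'(\zeta)$ are $O(c_w)$. The factor $|z-p_w|^{-2\Re s}$ is a smooth multiplier. Lemma \ref{hyp} applies to $\{z_v\}$ and $\{p_w\}$ by (c). Together with Minkowski's inequality in $\zeta$, it gives the required bound for $M\phi(z_v)$.

In $h(M\phi)'$, the terms in which the derivative falls on $w'(z)^s$ carry the additional smooth factor $-2hs/(z-p_w)$, and are bounded in the same way. The remaining terms have $\ell^2$-norm $O(h^{1+\sigma-\delta}\|\phi\|_*)$ by Cauchy--Schwarz. This proves \eqref{contract}.

For small $h$ we thus have $\|M\phi\|_*\leq\frac12\|\phi\|_*$. By \eqref{easy}, the series $\sum_{k\geq0}M^kN$ converges to a left inverse of $1-\cL_s$ on $C^1(I)$, and it satisfies the stated bound. It is the inverse, since the index is zero.
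\end{proof}

\section{Proof of Theorem \ref{main3}}\label{proof3}
The finiteness of $\mathcal R_\sigma$ follows from Proposition \ref{resolvent}.

\subsection{Decomposition of a horocycle}
If $g\in G$ and $g\cdot\infty\neq\infty$, write
\[
g\cdot u=z(g)-\frac{\ell(g)}{u-t(g)}.
\]
Then $(z,\ell,t)\in\RR\times\RR_{>0}\times\RR$ are smooth coordinates. Right multiplication by $n_u$ sends them to $(z,\ell,t-u)$, and right multiplication by $a_y$ sends them to $(z,\ell/y,t/y)$. Left multiplication by $w$ sends $(z,\ell)$ to $(wz,\ell w'(z))$.

Regard a radial point $x$ as a coset in $G$. For $g\in x$ we have $z(g)\in\Lambda\cap I_b$ for some letter $b$. Let $J(g)$ be the image under $g^{-1}$ of the complement of the interior of $I_b$. It is a compact interval of length $\asymp\ell(g)$ that contains $t(g)$.

Call the elements $ag$ with $a\neq b^{-1}$ the \emph{children} of $g$, and call $b^{-1}g$ its \emph{parent}. This makes $x$ a tree, in which the descendants of $g$ (including $g$) are the $wg$ with $w\to z(g)$. The intervals $J(ag)=g^{-1}(I_{a^{-1}})$ of the children are disjoint and contained in $J(g)$. They cover $J(g)\cap g^{-1}\Lambda$. Every point of $\RR\cap g^{-1}\Lambda$, which is the support of $\mu_x$, lies in arbitrarily short intervals of the tree.

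For a compact interval $J$, let $\cW(x,J)$ be the set of $g\in x$ such that $J(g)\subset J$, but the interval of the parent of $g$ is not contained in $J$. The interval of the parent then contains an endpoint of $J$. So $\cW(x,J)$ has $O(1)$ elements with $\ell(g)$ in any dyadic range, and
\begin{equation}\label{whitney}
\sum_{g\in\cW(x,J)}\ell(g)^c\ll_c|J|^c\qquad(c>0).
\end{equation}

Fix $\chi\in C_c^\infty(G)$ with $\sum_{g\in x'}\chi(g)=1$ for all $x'\in\Omega$. Put $F=\chi f$, so that $f(x')=\sum_{g\in x'}F(g)$ for all $x'$. For $z=z(g)\in I$ and $\ell=\ell(g)$, define
\[
\psi(z,\ell)=\int_\RR F(gn_u)\,du,\qquad U(z,\ell)=\sum_{w\to z}\psi\big(wz,\ell w'(z)\big).
\]
If $g\in x$ and $F(gn_u)\neq0$, then $\ell(g)\asymp1$ and $|u-t(g)|\ll1$. Only $O(1)$ elements $g\in x$ have $\ell(g)\asymp1$ and $J(g)$ within a given bounded distance of an endpoint of $J$. For all other $g$, the integral $\int_JF(gn_u)\,du$ equals $\psi(z(g),\ell(g))$ if $J(g)\subset J$, and vanishes otherwise. Hence
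\begin{equation}\label{renewal}
\int_Jf(xn_u)\,du=\sum_{g\in\cW(x,J)}U(z(g),\ell(g))+O(\|F\|_\infty).
\end{equation}
This holds for any compactly supported continuous $F$ with $f(x')=\sum_{g\in x'}F(g)$. The implied constant depends only on $\Gamma$ and the support of $F$.

\subsection{Proof of (i)}
By approximation, after slightly enlarging $\Omega$, we may assume that $f$ is smooth. Put $\psi_s(z)=\int_0^\infty\psi(z,\ell)\ell^{-s-1}\,d\ell$. The function $\psi$ is supported where $\ell\asymp1$, and its Sobolev norm of order three is $O(\|f\|_{\cS^3})$. The one-dimensional Sobolev inequality, Cauchy--Schwarz and Plancherel's theorem give
\[
\int_{\Re s=c}\big(|s|\,\|\psi_s\|_\infty+\|\psi_s'\|_\infty\big)\,|ds|\ll\|f\|_{\cS^3}\qquad(0<c\leq1).
\]
By Mellin inversion,
\[
U(z,\ell)=\frac1{2\pi i}\int_{\Re s=1}\ell^s\,(1-\cL_s)^{-1}\psi_s(z)\,ds.
\]
Choose $\sigma'\in(\frac\delta2,\sigma)$ such that $Z$ has no zero with $\sigma'\leq\Re s<\sigma$. By Proposition \ref{resolvent}, we may move the contour to $\Re s=\sigma'$. For all $\ell>0$ this gives
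\begin{equation}\label{Uexp}
U(z,\ell)=\sum_{s\in\mathcal R_\sigma\cup\{\delta\}}u_s(z,\ell)+O\big(\|f\|_{\cS^3}\ell^{\sigma'}\big),
\end{equation}
where $u_s$ is the residue at $s$.

Each $u_s$ is $\ell^s$ times a polynomial in $\log\ell$ with coefficients in $C^1(I)$. Its degree is at most $k_s$, where $k_s+1$ is the order of the pole. The map $f\mapsto u_s$ is linear, bounded and of finite rank. Expand
\[
u_s(z,T\ell)=\sum_{k=0}^{k_s}u_{s,k}(z,\ell)\,T^s\log^kT,
\]
and define
\[
b_{s,k}(f;x)=\sum_{g\in\cW(x,B_1)}u_{s,k}(z(g),\ell(g)).
\]
By \eqref{whitney}, this is $O(\|f\|_{\cS^3})$.

The map $g\mapsto ga_T$ is a bijection from $\cW(x,B_T)$ to $\cW(xa_T,B_1)$, and it divides $\ell$ by $T$. Insert \eqref{Uexp} in \eqref{renewal} and use \eqref{whitney}. This gives the expansion in (i), except that the term coming from $s=\delta$ is still to be identified.

Let $\mu$ be the Patterson--Sullivan measure on $\Lambda\subset\RR$ in the Euclidean normalization, so that $d\mu(w\zeta)=w'(\zeta)^\delta d\mu(\zeta)$. For $g\in x$, the measure $\mu_x$ is the image under $g^{-1}$ of $((g^{-1})')^\delta\,d\mu$. Therefore
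\begin{equation}\label{mass}
\mu_x(J(g))=\ell(g)^\delta\varphi(z(g)),\qquad\varphi(z)=\int_{\Lambda\setminus I_b}\frac{d\mu(\zeta)}{|z-\zeta|^{2\delta}}\quad(z\in I_b).
\end{equation}
The transformation rule for $\mu$ gives $\cL_\delta\varphi=\varphi$. Hence $u_\delta=c(f)\ell^\delta\varphi(z)$ for a constant $c(f)$.

The intervals $J(g)$, $g\in\cW(x,B_T)$, are disjoint and cover $\mu_x$-almost all of $B_T$. So the term in question is $c(f)\mu_x(B_T)$. All other terms are $o(T^\delta)$, and \eqref{qual} and \eqref{shadow} give $c(f)=\fm(f)$.\qed

\subsection{Proof of (ii)}
Suppose that $Z(s_*)=0$, with $s_*\neq\delta$ and $\Re s_*>\sigma$. By density, there is a $\phi\in C^\infty(I)$ such that $(1-\cL_s)^{-1}\phi$ has a pole at $s_*$. Choose $\xi\in C_c^\infty(\RR_{>0})$ with $\int\xi(\ell)\ell^{-s_*-1}\,d\ell\neq0$. Using the coordinates $(z,\ell,t)$, choose $F\in C_c^\infty(G)$ with $\psi(z,\ell)=\phi(z)\xi(\ell)$ for $z\in I$. Put $f(x)=\sum_{g\in x}F(g)$.

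Every interval becomes symmetric when the base point is moved along its horocycle. So the hypothesis applies to $J=J(g)$ whenever $\ell(g)$ is large, and in that case $\cW(x,J)=\{g\}$. Every $(z,\ell)\in\Lambda\times\RR_{>0}$ arises from some $g$. By \eqref{renewal} and \eqref{mass},
\[
U(z,\ell)=\fm(f)\ell^\delta\varphi(z)+O(\ell^\sigma)\qquad(z\in\Lambda,\ \ell\to\infty).
\]
Also, $U$ is locally bounded and vanishes for small $\ell$. For $z\in\Lambda$, its Mellin transform $(1-\cL_s)^{-1}\psi_s(z)$ is therefore holomorphic at $s_*$.

Let $\phi_*\neq0$ be the leading Laurent coefficient of $(1-\cL_s)^{-1}\phi$ at $s_*$. We have just shown that $\phi_*$ vanishes on $\Lambda$. Since $\phi_*\in C^1(I)$, it follows that $|\phi_*|\ll r(w)$ on $I_w$. Moreover $\phi_*=\cL_{s_*}^n\phi_*$ for every $n$, so
\[
\|\phi_*\|_\infty\ll\sum_{w\text{ of length }n}r(w)^{1+\Re s_*}\longrightarrow0\qquad(n\to\infty).
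\]
This contradiction shows that $\sigma\geq\Theta$.\qed

\begin{thebibliography}{99}
\bibitem{Ar} H. Araki, \emph{On an inequality of Lieb and Thirring}, Lett. Math. Phys. 19 (1990).
\bibitem{Be} S. Beigi, \emph{Sandwiched R\'enyi divergence satisfies data processing inequality}, J. Math. Phys. 54 (2013).
\bibitem{Bo} D. Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Progr. Math. 318, Birkh\"auser, 2016.
\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem{BD1} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem{BD2} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).
\bibitem{BF} A. Bufetov and G. Forni, \emph{Limit theorems for horocycle flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
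\bibitem{Bu} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).
\bibitem{CD} A. Cohen and S. Dyatlov, \emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.
\bibitem{DS} S. G. Dani and J. Smillie, \emph{Uniform distribution of horocycle orbits for Fuchsian groups}, Duke Math. J. 51 (1984).
\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. 354 (2017).
\bibitem{DZa} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem{DZw} S. Dyatlov and M. Zworski, \emph{Fractal uncertainty for transfer operators}, Int. Math. Res. Not. (2020).
\bibitem{Ed} S. C. Edwards, \emph{Effective equidistribution of the horocycle flow on geometrically finite hyperbolic surfaces}, arXiv:1903.04290.
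\bibitem{FF} L. Flaminio and G. Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. 119 (2003).
\bibitem{GZ} L. Guillop\'e and M. Zworski, \emph{Scattering asymptotics for Riemann surfaces}, Ann. of Math. 145 (1997).
\bibitem{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).
\bibitem{JN} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. 22 (2012).
\bibitem{La} S. P. Lalley, \emph{Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits}, Acta Math. 163 (1989).
\bibitem{LO} M. Lee and H. Oh, \emph{Effective circle count for Apollonian packings and closed horospheres}, Geom. Funct. Anal. 23 (2013).
\bibitem{MS} F. Maucourant and B. Schapira, \emph{Distribution of orbits in $\RR^2$ of a finitely generated group of $\mathrm{SL}(2,\RR)$}, Amer. J. Math. 136 (2014).
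\bibitem{MO} A. Mohammadi and H. Oh, \emph{Classification of joinings for Kleinian groups}, Duke Math. J. 165 (2016).
\bibitem{Na} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).
\bibitem{So} L. Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.
\bibitem{St} A. Str\"ombergsson, \emph{On the deviation of ergodic averages for horocycle flows}, J. Mod. Dyn. 7 (2013).
\bibitem{TW} N. Tamam and J. M. Warren, \emph{Effective equidistribution of horospherical flows in infinite volume rank one homogeneous spaces}, arXiv:2007.03135.
\end{thebibliography}
\end{document}
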